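\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Tight Quadratic Bound on the Cost of Removing XOR Gates from Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By results of Khrapchenko (1971) and Pratt (1975), the worst-case size of a De Morgan formula equivalent to a formula with $n$ leaves over the full binary basis lies between $n^2$ and $O(n^{\log_2 10/\log_2 3})=O(n^{2.096})$. We close this gap by showing that $2n^2$ leaves always suffice. We also show that if the formula has only $t\geq 1$ XOR gates, then the worst case is of order $tn$. The proof is an induction on two quantities at once: the De Morgan size, and an averaged cost of writing a function as a sum modulo 2 of simpler ones.

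\textbf{Keywords.} Boolean formula, De Morgan basis, formula size, change of basis.
\end{abstract}

\section{Introduction}

The size of the smallest formula for a Boolean function depends on which gates are allowed. Any two finite complete bases give polynomially related sizes~\cite{Sp71,Pr75}, and a basic question is to find the degree of the polynomial. This paper answers the question for the two most common bases. A \emph{De Morgan formula} has binary AND and OR gates, and its leaves are variables or their negations. A formula over the \emph{full binary basis} may use every gate with two inputs; in effect, it has XOR gates as well. Let $L(f)$ and $L_\oplus(f)$ be the least number of leaves of a formula for $f$ of the first and second kind respectively. Formal definitions are in Section~\ref{sec:definitions}.

Subbotovskaya~\cite{Su61} proved that $L$ can be of larger order than $L_\oplus$. Khrapchenko~\cite{Kh71} proved that the parity of $n$ variables, for which $L_\oplus=n$, has $L\geq n^2$. In the other direction, Pratt~\cite{Pr75} showed that every function satisfies
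\[
	L(f)=O\bigl(L_\oplus(f)^{\log_3 10}\bigr),\qquad \log_3 10=2.0959\ldots
\]
(see also Chapter~7 of~\cite{We87}). To our knowledge, neither exponent has been improved since. We show that the lower one is correct.

\begin{theorem}
	\label{thm:main}
	Every Boolean function $f$ satisfies $L(f)\leq 2\,L_\oplus(f)^2$.
\end{theorem}

So, up to a factor of two, no function benefits more from XOR gates than parity does. Theorem~\ref{thm:main} is the case of the next inequality in which all $g_i$ are literals.

\begin{theorem}
	\label{thm:weighted}
	Take a formula over the full binary basis with $k$ leaves, and let $f$ be obtained by substituting an arbitrary Boolean function $g_i$ for the $i$-th leaf, for each $i$. Then
	\[
		L(f)\leq 2\Bigl(\sqrt{L(g_1)}+\cdots+\sqrt{L(g_k)}\Bigr)^2 .
	\]
	The constant $2$ in this inequality is the best possible.
\end{theorem}

This also determines the price of a given number of XOR gates.

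\begin{corollary}
	\label{cor:few}
	Let $1\leq t<n$. If $f$ has a formula over $\{\wedge,\vee,\neg,\oplus\}$ with at most $n$ leaves and $t$ XOR gates, then $L(f)\leq 20\,tn$. Some such $f$ has $L(f)\geq tn/8$.
\end{corollary}

Related comparisons have been studied in several settings. The ordering of Boolean bases by their effect on formula size is investigated in~\cite{Su63,Ch00}. For the conversion of formulas into branching programs, the exponent $1.195$ of~\cite{SWW99} was lowered to $1+\epsilon$ in~\cite{Gi01}. In modal logic, by contrast, removing XOR can cost an exponential factor~\cite{BKS25}.

The rest of the introduction outlines the construction and explains where the constants come from. Section~\ref{sec:definitions} introduces the averaged cost and describes how it changes at a gate. Section~\ref{sec:proof} contains the induction and the proofs of the results above.

\subsection{Outline of the Construction}

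The classical way of restructuring a formula is to split it near its centroid and to treat the pieces recursively~\cite{Sp71,BKM73,Pr75}. Pratt's exponent appears when the centroid is an XOR gate that separates three pieces of equal size. The best De Morgan formula for the parity of three inputs has $2+4+4=10$ leaves, while a quadratic bound allows only $9$. If all gates are XOR gates, one avoids this loss by regrouping the terms into two equal halves, as in Yablonskii's formula for parity~\cite{Ya54}. AND gates are the obstacle to regrouping, because splitting $f\wedge g$ into several terms creates a copy of $g$ in each term.

We therefore keep a function as a sum $f_1\oplus\cdots\oplus f_r$ of \emph{blocks}, and postpone the decision of how to assemble them. Each block has a \emph{width}, which is a power of two. As in Kraft's inequality, a block of width $2^{-d}$ is meant to be placed at depth $d$ in a tree of XOR gates, where it will be copied $2^d$ times. Let $c_f(s)$ be the least total cost of the copies when the total width is at most $s$. The construction has three ingredients.
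\begin{enumerate}[(i)]
	\item The function $c_f$ is irregular, so we control only its integral $I(f)$ over $[1,2]$. The quantity $\sqrt{I}$ is subadditive at XOR gates, with no loss.
	\item At an AND gate $f\wedge g$, only the wide blocks of $f$ are multiplied by $g$. The narrow blocks are left as they are. This causes an error when $g=0$, which is corrected inside the widest block, where the correction is cheap.
	\item To recover $L(f)$ from bounds on $I$, we split the formula near its centroid. If the AND gates above the splitting point have small side inputs, these are duplicated. Otherwise they are all moved to the top of the formula at once.
\end{enumerate}
The identities in~(iii) are variants of those of Brent, Kuck and Maruyama~\cite{BKM73} and of Spira~\cite{Sp71}. The averaging in~(i) and the correction in~(ii) are, as far as we know, new.

\subsection{Heuristic Analysis of the Construction}

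This subsection is only motivation. Suppose that formulas of size $n$ satisfy $I\leq n^2$ and $L\leq\kappa n^2$, and let us ask which values of $\kappa$ can be carried through an induction.

Consider an AND gate whose inputs $f$ and $g$ have sizes $p$ and $q$, with $q$ much smaller than $p$. Call a block wide if its width is at least $\tau$. Multiplying the wide blocks by $g$ adds about $L(g)/\tau$ to $I$, and dealing with the narrow ones adds about $\tau L(f)/4$. The total is at most about $\kappa(q^2/\tau+\tau p^2/4)$. Its minimum over real $\tau$ is $\kappa pq$, and restricting $\tau$ to powers of two loses at most a factor $3/(2\sqrt2)$. The available increase is $(p+q)^2-p^2\approx 2pq$. So we need
\[
	\kappa\leq \frac{4\sqrt2}{3}=1.885\ldots
\]
The definition of $I$ gives only $L\leq 2I$, which narrowly misses this requirement. Step~(iii) supplies the rest: it works for $\kappa\geq 1.863$. We will take $\kappa=15/8$.

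\section{Formulas and Decompositions}
\label{sec:definitions}

\subsection{The Model}
\label{subsec:model}

We write $fg$ for $f\wedge g$ and $\bar f$ for the negation of $f$. Leaves labeled by constants are not counted, so $L(0)=L(1)=0$. By De Morgan's laws and the identity $f\oplus g=f\bar g\vee\bar fg$,
\begin{equation}
	\label{eq:basic}
	\begin{gathered}
		L(\bar f)=L(f),\qquad L(fg),\,L(f\vee g)\leq L(f)+L(g),\\
		L(f\oplus g)\leq 2L(f)+2L(g).
	\end{gathered}
\end{equation}
These are the only properties of $L$ used in the proof of the inequality in Theorem~\ref{thm:weighted}.

A binary gate that depends on both inputs is an AND gate or an XOR gate, up to negating its inputs and its output. The other binary gates can be deleted. So, unless stated otherwise, a \textbf{formula} will be a rooted binary tree in which every internal vertex is an AND gate or an XOR gate, every leaf is labeled by a Boolean function, and the output of any vertex may be negated. Such a negation is regarded as a part of the subformula rooted at that vertex.

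If some subformulas are replaced by constants, the constants can be eliminated gate by gate. The result is either a constant or a formula whose leaves are among the leaves that were not replaced. We will do this simplification without mentioning it.

\subsection{Decompositions and Their Averaged Cost}

A \emph{power of two} means a number $2^j$ with $j\in\mathbb Z$. Each positive dyadic rational $z$ is a finite sum of distinct powers of two in a unique way. We call these powers the \emph{digits} of $z$, and we denote the sum of their reciprocals by $\beta(z)$. For example, $\beta(7/4)=1+2+4$ and $\beta(2)=1/2$.

\begin{definition}
	A \textbf{decomposition} of $f$ is a representation $f=f_1\oplus\cdots\oplus f_r$, with $r\geq1$, together with a power of two $w_i$ for each $i$. The functions $f_i$ are the \textbf{blocks}, and $w_i$ is the \textbf{width} of $f_i$. The width of the decomposition is $\sum_i w_i$ and its \textbf{cost} is $\sum_i L(f_i)/w_i$. For real $s>0$, let $c_f(s)$ be the infimum of the costs of the decompositions of $f$ of width at most $s$. The \textbf{averaged cost} of $f$ is
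	\[
		I(f):=\int_1^2c_f(s)\,ds .
	\]
\end{definition}

The function $c_f$ is finite and nonincreasing, so the integral exists. Negating one block shows that $c_{\bar f}=c_f$, and hence $I(\bar f)=I(f)$. Doubling or halving all widths, and concatenating two decompositions, give respectively
\begin{equation}
	\label{eq:c}
	c_f(2s)=\tfrac12c_f(s),\qquad c_{f\oplus g}(s+t)\leq c_f(s)+c_g(t).
\end{equation}

\begin{lemma}
	\label{lem:normal}
	Suppose that $f$ has a decomposition of width $w$ and cost $c$, and let $z\geq w$ be a dyadic rational. Then $f$ has a decomposition of cost at most $c$ that consists of one block for each digit of $z$, with that digit as its width.
\end{lemma}

\begin{proof}
	Add blocks equal to the zero function until the width is $z$. As long as two blocks $g$ and $h$ have the same width $u$, replace them by the block $g\oplus h$ with width $2u$. By~\eqref{eq:basic}, one has $L(g\oplus h)/(2u)\leq L(g)/u+L(h)/u$, so the cost does not increase. At the end, the widths are distinct and their sum is $z$.
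\end{proof}

\begin{lemma}
	\label{lem:I}
	For every $f$ and every $a>0$,
	\[
		c_f(1)=L(f),\qquad \tfrac12L(f)\leq I(f)\leq L(f),\qquad \int_a^{2a}c_f(s)\,ds=I(f).
	\]
\end{lemma}

\begin{proof}
	A single block of width $1$ gives $c_f(1)\leq L(f)$, and Lemma~\ref{lem:normal} with $z=1$ gives the reverse inequality. The second claim follows since $c_f(2)\leq I(f)\leq c_f(1)$. By~\eqref{eq:c} and a change of variable, $\int_2^{2a}c_f=\int_1^a c_f$, which gives the third.
\end{proof}

\subsection{The Effect of a Gate}

First, we consider XOR gates.

\begin{lemma}
	\label{lem:xor}
	Let $f$ and $g$ be Boolean functions.
	\begin{enumerate}[(i)]
		\item If $I(f)\leq p^2$ and $I(g)\leq q^2$, where $p,q>0$, then $I(f\oplus g)\leq(p+q)^2$.
		\item For every $0<\sigma\leq\frac13$,
		\[
			L(f\oplus g)\leq\frac{2I(f)}{1-\sigma}+\frac{I(g)}{\sigma}.
		\]
	\end{enumerate}
\end{lemma}

\begin{proof}
	(i) Let $\alpha=p/(p+q)$. Integrate $c_{f\oplus g}(s)\leq c_f(\alpha s)+c_g((1-\alpha)s)$ over $[1,2]$. By Lemma~\ref{lem:I}, this gives
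	\[
		I(f\oplus g)\leq \frac{I(f)}{\alpha}+\frac{I(g)}{1-\alpha}\leq(p+q)^2 .
	\]

	(ii) Average the inequality $L(f\oplus g)=c_{f\oplus g}(1)\leq c_f(1-s)+c_g(s)$ over $s\in[\sigma,2\sigma]$. The mean of the last term is $I(g)/\sigma$. The other term contributes the mean of $c_f$ over $[1-2\sigma,1-\sigma]$. Since $c_f$ is nonincreasing and $1-2\sigma\geq(1-\sigma)/2$, this is at most the mean of $c_f$ over $[(1-\sigma)/2,1-\sigma]$, which equals $2I(f)/(1-\sigma)$.
\end{proof}

Now we turn to AND gates. Part~(ii) of the next lemma is the correction described in the introduction. Its point is that the narrow blocks do not contribute to the coefficient of $L(g)$.

\begin{lemma}
	\label{lem:pointwise}
	Let $\tau\leq1$ be a power of two and let $z\in[1,2]$ be a multiple of $\tau$.
	\begin{enumerate}[(i)]
		\item One has $c_{fg}(z)\leq c_f(z)+\beta(z)L(g)$.
		\item If $z<2$ and $0\leq x<\tau/2$, then
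		\[
			c_{fg}(z+2x)\leq c_f(z+x)+\bigl(\beta(z)+1\bigr)L(g).
		\]
	\end{enumerate}
\end{lemma}

\begin{proof}
	(i) By Lemma~\ref{lem:normal}, it is enough to consider decompositions of $f$ whose widths are the digits of $z$. Multiply each block by $g$. This gives a decomposition of $fg$, and the cost grows by at most $\beta(z)L(g)$.

	(ii) Take a decomposition of $f$ of width $w\leq z+x$ and cost $c$. By Lemma~\ref{lem:normal}, we may assume that $w\geq z$ and that the widths are the digits of $w$. Since $0\leq w-z<\tau$, these are the digits of $z$ together with those of $w-z$. Call the corresponding blocks \emph{wide} and \emph{narrow} respectively. Let $f_1,\ldots,f_r$ be the wide blocks, where $f_1$ has width $1$. Let $h$ be the sum modulo 2 of the narrow blocks and let $c'$ be their total cost (if there are none, $h=0$ and $c'=0$). Their total width is at most $x<1/2$, so
	\begin{equation}
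		\label{eq:tail}
		2L(h)=c_h(1/2)\leq c' .
	\end{equation}
	We claim that
	\begin{equation}
		\label{eq:correction}
		fg=(f_1g\vee h\bar g)\oplus f_2g\oplus\cdots\oplus f_rg\oplus h .
	\end{equation}
	Indeed, the right hand side is $f_1\oplus\cdots\oplus f_r\oplus h=f$ when $g=1$, and it is $h\oplus h=0$ when $g=0$.

	Give the first $r$ terms of~\eqref{eq:correction} the widths of $f_1,\ldots,f_r$. Replace the last term by the narrow blocks, with their widths doubled. This is a decomposition of $fg$ of width at most $z+2x$. The new wide blocks cost at most $(c-c')+\beta(z)L(g)+L(g)+L(h)$, and the new narrow blocks cost $c'/2$. By~\eqref{eq:tail}, the total is at most $c+(\beta(z)+1)L(g)$. Taking the infimum over the initial decomposition proves the claim.
\end{proof}

\begin{lemma}
	\label{lem:and}
	For all $f,g$ and every power of two $\tau\leq2$,
	\[
		I(fg)\leq I(f)+\frac\tau4L(f)+\Bigl(\frac1\tau+\frac12\Bigr)L(g).
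	\]
\end{lemma}

\begin{proof}
	For $\tau=2$, the claim follows from $I(fg)\leq L(f)+L(g)$ and $\frac12L(f)\leq I(f)$. So assume $\tau\leq1$, and let $Z$ be the set of the $1/\tau$ multiples of $\tau$ in $[1,2)$. Write $s\in[1,2)$ as $s=z+x$ with $z\in Z$ and $0\leq x<\tau$.

	If $x<\tau/2$, then $s+\tau/2\geq z+2x$. So part~(ii) of Lemma~\ref{lem:pointwise} gives
	\[
		c_{fg}(s+\tau/2)\leq c_f(s)+\bigl(\beta(z)+1\bigr)L(g).
	\]
	If $x\geq\tau/2$, then $s\leq z+\tau\leq s+\tau/2$. So part~(i), applied at $z+\tau$, gives
	\[
		c_{fg}(s+\tau/2)\leq c_f(s)+\beta(z+\tau)L(g).
	\]
	Every element of $Z$ has the digit $1$, and each of the digits $\frac12,\frac14,\ldots,\tau$ occurs in exactly half of the elements. Hence the mean of $\beta$ on $Z$ is $1+\frac12(2+4+\cdots+1/\tau)=1/\tau$. Therefore
	\[
		\sum_{z\in Z}\beta(z)=\tau^{-2},\qquad \sum_{z\in Z}\beta(z+\tau)=\tau^{-2}-\beta(1)+\beta(2)=\tau^{-2}-\tfrac12 .
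	\]
	Integrating over $s$, we obtain
	\begin{align*}
		\int_{1+\tau/2}^{2+\tau/2}c_{fg}
		&\leq I(f)+\frac\tau2\Bigl(2\tau^{-2}+\tau^{-1}-\frac12\Bigr)L(g)\\
		&=I(f)+\Bigl(\frac1\tau+\frac12-\frac\tau4\Bigr)L(g).
	\end{align*}
	In addition,
	\[
		\int_{2+\tau/2}^{2+\tau}c_{fg}\leq\frac\tau2\,c_{fg}(2)=\frac\tau4L(fg)\leq\frac\tau4L(f)+\frac\tau4L(g).
	\]
	By Lemma~\ref{lem:I} with $a=1+\tau/2$, the two integrals add up to $I(fg)$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

Throughout this section, $\kappa:=15/8$. A \textbf{weighted formula} is a formula in which every leaf is given a positive real \textbf{size}, such that a leaf of size $m$ labeled by $g$ satisfies
\begin{equation}
	\label{eq:leaf}
	L(g)\leq\frac{\kappa}{2}\,m^2 .
\end{equation}
The size $|F|$ of a weighted formula $F$ is the sum of the sizes of its leaves. Leaves keep their sizes in all formulas derived from $F$.

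\subsection{Splitting the Formula}
\label{subsec:splitting}

Let $F$ be a weighted formula of size $n$ with at least two leaves. Put $F_0:=F$. As long as $|F_{i-1}|>2n/3$ and $F_{i-1}$ is not a leaf, let $F_i$ be the larger of the two subformulas entering its top gate and let $H_i$ be the other one, breaking ties arbitrarily. The process stops at some $F_k$ with $k\geq1$, and
\begin{equation}
	\label{eq:path}
	|F_k|>n/3,\qquad |F_{i-1}|>2n/3,\qquad |H_i|\leq n/2\qquad(1\leq i\leq k).
\end{equation}
Let $f$, $f_i$ and $h_i$ be the functions computed by $F$, $F_i$ and $H_i$. Let $S$ be the set of $i\in\{1,\ldots,k\}$ such that the top gate of $F_{i-1}$ is an AND gate. So, up to negation, $f_{i-1}$ equals $f_ih_i$ if $i\in S$ and $f_i\oplus h_i$ otherwise. The next lemma gives two ways of rebuilding $f$.

\begin{lemma}
	\label{lem:split}
	With the above notation, the following hold.
	\begin{enumerate}[(i)]
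		\item Let $h=\bigwedge_{i\in S}h_i$ (with $h=1$ if $S$ is empty). Let $b$ be the function obtained from $F$ by replacing $F_k$ with $0$. Then $f=hf_k\oplus b$.
		\item Let $j\in S$ and $h=\bigwedge_{i\in S,\,i\leq j}h_i$. Let $u$ be obtained from $F$ by replacing $H_i$ with $1$ for all $i\in S$ with $i\leq j$. Let $v$ be obtained from $F$ by replacing $F_{j-1}$ with the constant value that it takes when $H_j$ outputs $0$. Then $f=hu\vee\bar hv$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	(i) Replace $F_k$ with a new variable $y$. Each gate on the path to the root applies an affine map over $\mathbb F_2$ to its input from the path. The slope of this map is $h_i$ if $i\in S$ and is $1$ otherwise. So the composition is $y\mapsto hy\oplus b$.

	(ii) When $h=1$, it is clear that $f=u$. When $h=0$, we have $h_i=0$ for some $i\in S$ with $i\leq j$. If $i=j$, then $F_{j-1}$ outputs the constant that replaces it. If $i<j$, then the output of $F_{i-1}$ does not depend on that of $F_i$, and $F_i$ contains $F_{j-1}$. In both cases, $f=v$.
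\end{proof}

\subsection{Analysis of the Construction}

\begin{theorem}
	\label{thm:induction}
	If $f$ is computed by a weighted formula of size $n$, then
	\begin{align}
		I(f)&\leq n^2,\label{eq:claimI}\\
		L(f)&\leq\kappa n^2.\label{eq:claimL}
	\end{align}
\end{theorem}

\begin{proof}
	We prove the two claims together by induction on the number of leaves. For a single leaf, they follow from~\eqref{eq:leaf} and $I\leq L$. Let $F$ have at least two leaves, and assume both claims for all weighted formulas with fewer leaves. Note that constants have $I=L=0$, so they satisfy the claims with any $n$.

	\medskip
	\emph{Proof of~\eqref{eq:claimI}.} Let the two subformulas entering the top gate have sizes $p\geq q$, so that $n=p+q$, and let them compute $g_1$ and $g_2$ respectively. If the gate is an XOR gate, the claim follows from part~(i) of Lemma~\ref{lem:xor}. If it is an AND gate, choose the power of two $\tau$ such that
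	\[
		y:=\frac{\tau p}{2q}\in\Bigl[\frac1{\sqrt2},\sqrt2\Bigr).
	\]
	Then $\tau<2\sqrt2$, and so $\tau\leq2$. By Lemma~\ref{lem:and} and the induction hypothesis,
	\begin{align*}
		I(f)=I(g_1g_2)&\leq p^2+\kappa\Bigl(\frac{\tau p^2}4+\frac{q^2}\tau\Bigr)+\frac\kappa2q^2\\
		&=p^2+\frac\kappa2\Bigl(y+\frac1y\Bigr)pq+\frac\kappa2q^2 .
	\end{align*}
	Here $y+1/y\leq3/\sqrt2$, so the coefficient of $pq$ is at most $45/(16\sqrt2)$. This is less than $2$ because $45^2=2025<2048$. Since also $\kappa/2<1$, we get $I(f)\leq(p+q)^2$.

	\medskip
	\emph{Proof of~\eqref{eq:claimL}.} Split $F$ as in Subsection~\ref{subsec:splitting}, and let
	\[
		m:=|F_k|,\qquad a:=\sum_{i\in S}|H_i| .
	\]
	There are three cases.

	\smallskip
	\textbf{Case 1: $m>2n/3$.} Then $F_k$ is a leaf. Let $b_0$ and $b_1$ be obtained from $F$ by replacing $F_k$ with $0$ and with $1$. One has $f=f_kb_1\vee\bar f_kb_0$. By~\eqref{eq:leaf} and the induction hypothesis,
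	\[
		L(f)\leq2L(f_k)+L(b_0)+L(b_1)\leq\kappa m^2+2\kappa(n-m)^2 .
	\]
	This is at most $\kappa n^2$, since $(n-m)^2\leq2m(n-m)$.

	\smallskip
	\textbf{Case 2: $m\leq 2n/3$ and $a\geq n/16$.} Let $j\in S$ be the least index for which
	\[
		\alpha:=\frac1n\sum_{i\in S,\,i\leq j}|H_i|\geq\frac1{16}.
	\]
	By~\eqref{eq:path} and the minimality of $j$, one has $\alpha\leq9/16$. Write $f=hu\vee\bar hv$ as in part~(ii) of Lemma~\ref{lem:split}. The formulas for $u$ and $v$ have fewer leaves than $F$. Their sizes are at most $(1-\alpha)n$ and $n-|F_{j-1}|<n/3$ respectively. Also,
	\[
		L(h)\leq\sum_{i\in S,\,i\leq j}\kappa|H_i|^2\leq\kappa\alpha^2n^2 .
	\]
	Therefore
	\[
		L(f)\leq2L(h)+L(u)+L(v)\leq\kappa n^2\Bigl(2\alpha^2+(1-\alpha)^2+\frac19\Bigr).
	\]
	The last factor is convex in $\alpha$. It equals $1-\frac{29}{256}+\frac19$ at $\alpha=\frac1{16}$ and $1-\frac{45}{256}+\frac19$ at $\alpha=\frac9{16}$. Both values are less than $1$, because $9\cdot29>256$. So $L(f)\leq\kappa n^2$.

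	\smallskip
	\textbf{Case 3: $m\leq2n/3$ and $a<n/16$.} Write $f=hf_k\oplus b$ as in part~(i) of Lemma~\ref{lem:split}. The function $hf_k$ has a formula built from $F_k$ and the $H_i$ with $i\in S$. Its size is $m+a<n$, so it omits some leaf of $F$. The formula for $b$ has size at most $n-m$ and also has fewer leaves than $F$. Put $\mu:=m/n$, so that $\frac13<\mu\leq\frac23$ by~\eqref{eq:path}. The induction hypothesis~\eqref{eq:claimI} and part~(ii) of Lemma~\ref{lem:xor} give, for every $0<\sigma\leq\frac13$,
	\[
		\frac{L(f)}{n^2}\leq\varphi_\sigma(\mu):=\frac2{1-\sigma}\Bigl(\mu+\frac1{16}\Bigr)^2+\frac{(1-\mu)^2}{\sigma}.
	\]
	Use $\sigma=\frac13$ if $\mu\leq\frac35$ and $\sigma=\frac14$ otherwise. Since $\varphi_\sigma$ is convex, it is enough to check the endpoints:
	\begin{align*}
		\varphi_{1/3}\bigl(\tfrac13\bigr)&=\tfrac{1385}{768}<1.804, &
		\varphi_{1/3}\bigl(\tfrac35\bigr)&=\tfrac{11499}{6400}<1.797,\\
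		\varphi_{1/4}\bigl(\tfrac35\bigr)&=\tfrac{869}{480}<1.811, &
		\varphi_{1/4}\bigl(\tfrac23\bigr)&=\tfrac{1609}{864}<1.863.
	\end{align*}
	All four values are less than $\kappa=1.875$. This proves~\eqref{eq:claimL} and completes the induction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:weighted}}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
	Eliminate the leaves for which $g_i$ is constant. If only a constant remains, there is nothing to prove. Otherwise, give the leaf $g_i$ the size $\sqrt{2L(g_i)/\kappa}$, so that~\eqref{eq:leaf} holds. By~\eqref{eq:claimL},
	\[
		L(f)\leq\kappa\Bigl(\sum_i\sqrt{2L(g_i)/\kappa}\Bigr)^2=2\Bigl(\sum_i\sqrt{L(g_i)}\Bigr)^2 .
	\]

	For the optimality of the constant, let $g_1=x_1\wedge\cdots\wedge x_m$, $g_2=y$ and $f=g_1\oplus g_2$. The function $f$ is neither increasing nor decreasing in any $x_i$. So every De Morgan formula for it contains both $x_i$ and $\bar x_i$, and $L(f)\geq2m$. On the other hand, $(\sqrt{L(g_1)}+\sqrt{L(g_2)})^2=(\sqrt m+1)^2$. The ratio $2m/(\sqrt m+1)^2$ tends to $2$.
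\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Apply Theorem~\ref{thm:weighted} to a smallest formula for $f$ over the full binary basis. Each $g_i$ is a literal, so $L(g_i)=1$.
\end{proof}

\begin{remark}
	The proof gives the slightly better bound $L(f)\leq\frac{15}8L_\oplus(f)^2$. Indeed, let all leaves be literals of size $1$. Condition~\eqref{eq:leaf} was used only for formulas with one leaf, where now $I=L=1$, and in Case~1, which now cannot occur because $n\geq2$. We have not determined the best constant in Theorem~\ref{thm:main}.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:few}}

For the lower bound, we use Khrapchenko's theorem~\cite{Kh71}, which is the following. Let $A$ and $B$ be nonempty sets of inputs such that $f$ equals $1$ on one of them and $0$ on the other. Let $E$ be the set of pairs in $A\times B$ that differ in exactly one coordinate. Then $L(f)\geq|E|^2/(|A||B|)$.

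\begin{proof}[Proof of Corollary~\ref{cor:few}]
	Mark the XOR gates of the formula, and also every other binary gate that has an XOR gate in each of its two input subformulas. There are at most $t-1$ gates of the second kind, so the number $M$ of marked gates is at most $2t-1$. The rest of the formula consists of two types of pieces, which have disjoint sets of leaves.
	\begin{itemize}
		\item There are $M+1$ XOR-free subformulas that enter marked gates. Such a subformula with $\ell$ leaves has $L\leq\ell$.
		\item Above each marked gate, there is a (possibly empty) chain of unmarked gates leading to the next marked gate or to the output. Its side inputs are XOR-free. So it applies a map $C(y)$ to its input $y$, which is either increasing in $y$ or decreasing in $y$. Accordingly, $C(y)=C(0)\vee C(1)y$ or $C(y)=C(1)\vee C(0)\bar y$. If the side inputs have $\ell$ leaves in total, then $L(C(0)),L(C(1))\leq\ell$.
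	\end{itemize}
	Replace each chain by the above expression. Then regard the subformulas of the first type and the functions $C(0),C(1)$ as the leaves $g_i$ of a new formula for $f$. A piece with $\ell$ leaves contributes at most $\sqrt\ell$ to $\sum_i\sqrt{L(g_i)}$ if it is of the first type, and at most $2\sqrt\ell$ otherwise. By the Cauchy--Schwarz inequality,
	\[
		\Bigl(\sum_i\sqrt{L(g_i)}\Bigr)^2\leq\bigl((M+1)+4M\bigr)n\leq10\,tn .
	\]
	So Theorem~\ref{thm:weighted} gives $L(f)\leq20\,tn$.

	For the lower bound, let $k=t+1$ and $m=\lfloor n/k\rfloor\geq n/(2k)$. Consider
	\[
		f=\bigoplus_{i=1}^k\;(x_{i1}\wedge\cdots\wedge x_{im}),
	\]
	which has $t$ XOR gates and at most $n$ leaves. Put $j=\lfloor k/2\rfloor$. Among the inputs $(x_{il})$ with at most one zero in each row, let $A$ and $B$ consist of those in which exactly $j+1$ rows and exactly $j$ rows, respectively, contain no zero. Each element of $A$ has $(j+1)m$ neighbors in $B$, and each element of $B$ has $k-j$ neighbors in $A$. By Khrapchenko's theorem,
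	\[
		L(f)\geq(j+1)(k-j)m\geq\frac{k^2m}{4}\geq\frac{tn}{8}.\qedhere
	\]
\end{proof}

\end{document}
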